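\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bT}{\mathbb T}\newcommand{\cE}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\val}{\operatorname{val}}
\newcommand{\ind}{\operatorname{ind}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wid}{\operatorname{width}}\newcommand{\an}{\mathrm{an}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Family Floer cohomology and the topology of Lagrangians in tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The family Floer mirror functor is defined on Lagrangians which bound no holomorphic disc. We show that such a Lagrangian in a linear symplectic torus satisfies the Green--Lazarsfeld theorem: its cohomology jump loci, for arbitrary local coefficients, are finite unions of translated subtori. We deduce that every oriented hyperbolic Lagrangian in a six-torus bounds a holomorphic disc for every tame almost complex structure. For very general fibred tori, so does every homologically essential prime Lagrangian other than a $3$-torus.
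\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}

One purpose of homological mirror symmetry is to bring algebraic geometry to bear on the topology of Lagrangian submanifolds. For a Lagrangian torus fibration without singular fibres, Abouzaid \cite{A14}, developing ideas of Fukaya, assembled the Floer cohomology groups of a Lagrangian with all the fibres into a twisted sheaf on a rigid analytic mirror. He later proved that the resulting functor is fully faithful \cite{A17,A21}. These theorems apply to \emph{tautologically unobstructed} Lagrangians: those which, for some tame almost complex structure $J$, bound no non-constant $J$-holomorphic disc.

In real dimension four, every Lagrangian with vanishing Maslov class has this property, and Abouzaid and Smith \cite{AS} used mirror symmetry to constrain such Lagrangians in the $4$-torus. In higher dimensions, discs of Maslov index zero persist under perturbation, and one would like to know which manifolds can avoid them. Displaceable Lagrangians cannot \cite{Ch}, and there are obstructed examples coming from tropical geometry \cite{Hi}. We know of no earlier general restriction, arising from the absence of discs, on the non-displaceable Lagrangians of a torus of higher dimension. The topology of Lagrangians in tori has also attracted attention through a recent, withdrawn, approach to the Hodge conjecture; see \cite{LS}.

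We obtain such a restriction by applying family Floer theory to a Lagrangian $L$ and its own translates. The Floer groups are parametrised by a rigid analytic torus, and they have two properties which are hard to reconcile. They are \emph{periodic}, since translation by a lattice vector returns $L$ to itself. Over the zero translation they are \emph{classical}, since there are no discs to deform the twisted cohomology of $L$. Analytic continuation spreads the classical jump loci over the whole parameter space, and only translated subtori can then be periodic.

The conclusion is the one that Green and Lazarsfeld \cite{GL} and Simpson \cite{Si} proved for compact K\"ahler manifolds. The strategy of comparing two incompatible algebraic structures is due to Simpson, and \cite{CL} is a non-archimedean result in the same spirit. Floer groups in families parametrised by flux appear in the work of Seidel \cite{Se} and Kartal \cite{Ka}. The convergence argument of Section \ref{sec:local} is Fukaya's \cite{Fu}, as used in \cite{A14}. Section \ref{sec:three} combines twisted zeta functions with finite covers, as does Liu's work \cite{Liu} on surface automorphisms.

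\subsection{Three examples}

Let $(V,\omega)$ be a symplectic vector space of dimension $2n$, let $\Gamma\subset V$ be a lattice, and let $X=V/\Gamma$. Call a subspace $U\subset V$ \emph{admissible} if both $U$ and its symplectic orthogonal $U^\omega$ are spanned by lattice vectors. Call a non-zero $\gamma\in\Gamma$ \emph{elliptic} if $\bR\gamma$ is admissible, or equivalently if the group $\omega(\gamma,\Gamma)$ is cyclic.

(1) If $\omega$ is rational, every rational subspace is admissible. For instance, $X$ may be a product $T^4\times T^2$. The product of a Maslov zero Lagrangian surface with an essential circle is then tautologically unobstructed, and the class of the circle is elliptic.

(2) Let $X=\bR^{2n}/\bZ^{2n}$ with $n\geq2$ and $\omega=\sum\Pi_{ij}\,dx_i\wedge dy_j$. Here $\Pi$ is symmetric and positive definite, and its entries $\Pi_{ij}$, $i\leq j$, are linearly independent over $\bQ$. This torus has a Lagrangian fibration whose mirror is a very general totally degenerate abelian variety. There are no elliptic vectors, because the entries of $\Pi a$ generate a group of rank $n$ for each non-zero $a\in\bZ^n$.

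(3) Let $X$ be the $n$-th power of an elliptic curve with complex multiplication, with $n\geq 2$, and let $\omega$ be a very general flat K\"ahler form. If $\gamma,\gamma'\in\Gamma$ are linearly independent over $\bR$, then $\omega(\gamma,\gamma')$ is a non-zero linear function of the K\"ahler form, so it does not vanish at a very general one. Hence the only admissible subspaces are $0$ and $V$, and there is no linear Lagrangian torus.

\subsection{Statement of the results}

By a Lagrangian we mean a closed, connected, embedded Lagrangian submanifold $L\subset X$ which is oriented and spin. No assumption is made on the Maslov class. Write $\varphi\colon\pi_1L\to\Gamma$ for the map induced by the inclusion.

Each point $z$ of the character torus $\bT=\Hom(\Gamma,\bC^*)$ defines a rank one local system on $L$. Given a local system $E$ of finite-dimensional complex vector spaces on $L$, the \emph{jump loci} are the closed subvarieties
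\begin{equation}
\Sigma^i_r(L,E)=\{z\in\bT \mid \dim H^i(L;E\otimes z)\geq r\}.
\end{equation}
For a rational subspace $U\subset V$, let $\bT_U$ be the subtorus of characters which are trivial on $\Gamma\cap U$. Its codimension is $\dim U$.

\begin{thm}\label{thm:linear}
If $L\subset X$ is tautologically unobstructed, then for all $E$, $i$ and $r$, every irreducible component of $\Sigma^i_r(L,E)$ is a translate of $\bT_U$ for some admissible subspace $U$.
\end{thm}

\begin{cor}\label{cor:nonvanishing}
If $L\subset X$ is tautologically unobstructed, there is an admissible subspace $U$ with $\dim U\leq n$ such that $H^*(L;z)\neq0$ for all $z\in\bT_U$. In particular, in Example $(3)$ the group $H^*(L;z)$ never vanishes, and no class in $H^1(X;\bZ)$ restricts to the class of a fibration of $L$ over the circle.
\end{cor}

In dimension three, the freedom to choose $E$ allows one to read off the geometry of $L$. Recall that an oriented $3$-manifold is spin, that it is a connected sum of prime manifolds, and that each irreducible summand decomposes into geometric pieces \cite{AFW}. Since $X$ is aspherical, each summand has a fundamental class in $H_3(X;\bZ)$, and these classes add up to $[L]$.

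\begin{thm}\label{thm:three}
Let $L$ be a tautologically unobstructed Lagrangian in a linear symplectic six-torus $X$.
\begin{enumerate}
\item The fundamental group of each hyperbolic piece of $L$ has cyclic image in $\Gamma$. Moreover, $L$ itself is not hyperbolic.
\item If $\Gamma$ has no elliptic vector, then every prime summand of $L$ with non-zero class in $H_3(X;\bZ)$ is a $3$-torus, and its class is a multiple of that of a linear Lagrangian torus.
\end{enumerate}
\end{thm}

Theorem \ref{thm:three} can be read as an existence theorem for holomorphic discs.

\begin{cor}
A Lagrangian $L$ in a linear symplectic six-torus $X$ bounds a non-constant $J$-holomorphic disc, for every tame $J$, in each of the following cases:
\begin{enumerate}
\item $L$ is hyperbolic;
\item $X$ is as in Example $(2)$, $[L]\neq0$, and $L$ is prime and is not a $3$-torus;
\item $X$ is as in Example $(3)$ and $[L]\neq0$. \qed
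\end{enumerate}
\end{cor}

The second case includes the graph manifolds which lift smooth tropical curves \cite{Mi,MR}. Thus instanton corrections are unavoidable for the natural candidates for the mirrors of curves, even though the fibration has no singular fibres and its fibres bound no discs. Example (1) shows that the hypothesis in Theorem \ref{thm:three}(2) is needed.

\subsection{What remains open}

These results fall short of the larger aims of the programme of \cite{A14}. They concern tori only and say nothing about singular fibres. They also do not constrain Lagrangians which bound discs but admit a bounding cochain, since the discs may then deform the jump loci. In particular, we do not know whether a hyperbolic manifold can be a Lagrangian in a six-torus at all. Nor do we know whether the hyperbolic pieces with cyclic image allowed by Theorem \ref{thm:three} occur.

\section{Background}

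\subsection{The character torus and its periods}

Let $\Lambda$ be the Novikov field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\bC$, $\lambda_i\in\bR$ and $\lambda_i\to+\infty$. It is complete for the valuation $\val$ and algebraically closed. Let $\bT^{\an}$ be the rigid analytic torus whose points are the homomorphisms $z\colon\Gamma\to\Lambda^*$. Since $\omega$ is non-degenerate, each point can be written uniquely as
\begin{equation}\label{eq:polar}
z(\gamma)=T^{\omega(\gamma,v)}\chi(\gamma),\qquad v=v(z)\in V,\quad \val\chi\equiv0 .
\end{equation}
We call $z$ \emph{unitary} if $v(z)=0$.

Fix a basis $\gamma_i$ of $\Gamma$. A \emph{box} is a subset of $V$ defined by inequalities $a_i\leq\omega(\gamma_i,v)\leq b_i$. The inverse image of a box in $\bT^{\an}$ is a product of closed annuli, and hence is affinoid. Its functions are the series $\sum f_\gamma z^\gamma$ such that $\val f_\gamma+\omega(\gamma,v)\to+\infty$ at each vertex $v$ of the box.

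The \emph{periods} are the points
\begin{equation}
q_\lambda(\gamma)=T^{\omega(\gamma,\lambda)},\qquad\lambda\in\Gamma .
\end{equation}
They form a subgroup, and $v(q_\lambda z)=v(z)+\lambda$. If $X$ has a linear Lagrangian fibration with a linear Lagrangian section, the quotient of $\bT^{\an}$ by the periods is the product of the mirror of \cite{A14} with its dual torus. We shall not need this interpretation.

We use three facts from \cite[Sections 2.2 and 2.3]{Co}.
\begin{itemize}
\item A rigid space is the union of its irreducible components. These are equidimensional, and an affinoid subdomain meets only finitely many of them.
\item A proper closed analytic subset of an irreducible space has smaller dimension. In particular, it contains no non-empty admissible open subset.
\item The analytification of an irreducible variety is irreducible.
\end{itemize}

\subsection{Jump loci}

The twisted cohomology of $L$ is computed by a finite complex of free $\bC[\Gamma]$-modules. Hence the functions $z\mapsto\dim H^i(L;E\otimes z)$ are upper semicontinuous in the Zariski topology, and the jump loci are compatible with extension of scalars to $\Lambda$. As we have not assumed that $L$ is graded, Floer theory will only see the total jump loci
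\begin{equation}
\Sigma_r=\Big\{z\in\bT \;\Big|\; \sum_i\dim H^i(L;E\otimes z)\geq r\Big\}.
\end{equation}

\begin{lem}\label{lem:total}
Each irreducible component $Z$ of $\Sigma^i_r(L,E)$ is an irreducible component of $\Sigma_s$ for some $s$.
\end{lem}
\begin{proof}
Let $a_j$ be the dimension of $H^j$ at the generic point of $Z$, and put $s=\sum a_j$. Let $Z'\supset Z$ be a component of $\Sigma_s$. At the generic point of $Z'$, the dimension of $H^j$ is at most $a_j$, and the total dimension is at least $s$. So equality holds for every $j$. Therefore $Z'\subset\Sigma^i_r(L,E)$, and $Z'=Z$.
\end{proof}

\subsection{Floer cohomology}\label{sec:floer}

Say that a tame almost complex structure is \emph{disc-free} for a Lagrangian if the Lagrangian bounds no non-constant holomorphic disc for it. Note that $X$ contains no non-constant holomorphic spheres. From now on, fix $L$, a disc-free structure $J_L$, and a local system $E$.

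Let $K$ be a Lagrangian transverse to $L$, with a disc-free structure $J_K$. Choose a generic path $J_t$ of tame structures from $J_L$ to $J_K$. For $x,y\in L\cap K$, consider the $J_t$-holomorphic strips $u\colon\bR\times[0,1]\to X$ satisfying
\begin{equation}
u(s,0)\in L,\quad u(s,1)\in K,\quad \lim_{s\to-\infty}u=x,\quad\lim_{s\to+\infty}u=y .
\end{equation}
Choose a lift $\hat x\in V$ of each intersection point. The lift of $u$ which starts at $\hat x$ ends at $\hat y+[u]$, for some $[u]\in\Gamma$. Write $\cE(u)=\int u^*\omega$.

The spin structures assign an orientation line $\delta_x$ to each intersection point, and an isomorphism $\delta_y\to\delta_x$ to each rigid strip. Tensoring this isomorphism with parallel transport along $u(\cdot,0)$ gives a map $d_u\colon E_y\otimes\delta_y\to E_x\otimes\delta_x$. For a unitary character $\chi$, the $\bZ/2$-graded Floer complex is
\begin{equation}\label{eq:floer}
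CF(L,K;\chi)=\bigoplus_x\Lambda\otimes_{\bC} E_x\otimes\delta_x,\qquad d=\sum_{u\text{ rigid}}T^{\cE(u)}\chi([u])\,d_u .
\end{equation}
This is the usual complex with coefficients in the local system $E\otimes\chi$ on $L$. In the absence of bubbling, it has the following standard properties; see \cite[Section 3]{A14} for the complex and its continuation maps, and \cite{Al} for the comparison with Morse theory.

\begin{itemize}
\item[(F1)] Its cohomology is independent of the path $J_t$. It is unchanged when a Hamiltonian diffeomorphism is applied to the pair $(K,J_K)$, and when $J_L$ and $J_K$ are deformed through disc-free structures.
\item[(F2)] If $(K,J_K)$ is a Hamiltonian image of $(L,J_L)$, its cohomology is isomorphic to $H^*(L;E\otimes\chi)$.
\end{itemize}

Indeed, the continuation maps in (F1) and the Piunikhin--Salamon--Schwarz maps in (F2) are defined by equations whose almost complex structure is disc-free at every boundary point. The usual homotopies therefore show that they are quasi-isomorphisms.

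We shall also need the following consequence of Chekanov's theorem.

\begin{lem}\label{lem:rank}
The group $\varphi(\pi_1L)$ has rank at least $n$.
\end{lem}
\begin{proof}
Let $U$ be its real span. If $\dim U<n$, there is a vector $v\in U^\omega\setminus U$. The Lagrangian lifts to a compact Lagrangian in the cover $V/\varphi(\pi_1L)$, which is geometrically bounded for the lift of $J_L$. The function $\omega(v,\cdot)$ is defined on this cover, and its flow is translation along $v$. Since the lifted Lagrangian has bounded image in $V/U$, a cut-off of this flow displaces it. By \cite{Ch}, the lift bounds a non-constant holomorphic disc, and hence so does $L$.
\end{proof}

\section{Local constructions}\label{sec:local}

\subsection{The family of translates}

Let $\tau_v$ denote translation by $v\in V$, and equip $L+v$ with the disc-free structure $(\tau_v)_*J_L$. For $z\in\bT^{\an}$ with components $(v,\chi)$ as in \eqref{eq:polar}, choose a Hamiltonian image $K$ of $L+v$ which is transverse to $L$, and set
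\begin{equation}
h(z)=\dim_\Lambda HF(L,K;\chi).
\end{equation}
This is well defined by (F1). Since $\tau_v$ depends only on $v$ modulo $\Gamma$, we have
\begin{equation}\label{eq:periodic}
h(q_\lambda z)=h(z)\qquad\text{for all }\lambda\in\Gamma .
\end{equation}
Property (F2) gives
\begin{equation}\label{eq:classical}
h(z)=\dim_\Lambda H^*(L;E\otimes z)\qquad\text{for unitary }z .
\end{equation}

\subsection{Moving one boundary condition}

Fix $v_0\in V$, a Hamiltonian image $(K,J_K)$ of $L+v_0$ transverse to $L$, and a regular path $J_t$. For small $w\in V$, the Lagrangian $K+w$ is transverse to $L$. Equipped with $(\tau_w)_*J_K$, it is a Hamiltonian image of $L+v_0+w$ with its given structure.

By isotopy extension for transverse pairs, there is a smooth family of diffeomorphisms $\psi_w$ of $X$, defined for $w$ near $0$, such that
\begin{equation}
\psi_0=\mathrm{id},\qquad\psi_w(L)=L,\qquad\psi_w(K)=K+w .
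\end{equation}
Tameness is an open condition. So there is a box $B$ with $0$ in its interior such that, for $w\in B$ and $\sigma,t\in[0,1]$, all the structures
\[
(\psi_{\sigma w})_*J_t\qquad\text{and}\qquad(\tau_{(1-\sigma)w}\psi_{\sigma w})_*J_K
\]
are tame. As $\sigma$ varies, the path $(\psi_{\sigma w})_*J_L$ is disc-free for $L$, and the second path above is disc-free for $K+w$. By (F1), we may therefore compute $h$ over $v_0+w$ using the pair $(L,K+w)$ and the path $(\psi_w)_*J_t$.

For this choice, $u\mapsto\psi_w\circ u$ identifies the regular moduli spaces for $(L,K)$ with those for $(L,K+w)$. Transport the orientation lines, the fibres of $E$, and the lifts $\hat x$ along the isotopy $\psi_{\sigma w}$. Then neither $d_u$ nor $[u]$ changes. Only the energy does.

\begin{lem}\label{lem:energy}
There are real numbers $b_x(w)$, for $x\in L\cap K$, such that every strip $u$ from $x$ to $y$ satisfies
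\begin{equation}
\cE(\psi_w\circ u)=\cE(u)+\omega([u],w)+b_y(w)-b_x(w).
\end{equation}
\end{lem}
\begin{proof}
Lift the isotopy to $V$, and put $u_\sigma=\psi_{\sigma w}\circ u$. By Stokes's theorem, the derivative of $\cE(u_\sigma)$ is the integral of $\omega(\partial_\sigma u_\sigma,du_\sigma)$ over the boundary of the strip.

Along $t=0$, both vectors are tangent to $L$, so the integrand vanishes. Along $t=1$, the vector $\partial_\sigma u_\sigma-w$ is tangent to $K+\sigma w$. This side is oriented by decreasing $s$, so it contributes
\[
\int_{\bR}\omega(\partial_su_\sigma,w)\,ds=\omega\big(\psi_{\sigma w}(\hat y)+[u]-\psi_{\sigma w}(\hat x),\,w\big).
\]
Integrate in $\sigma$, and set $b_x(w)=\int_0^1\omega(\psi_{\sigma w}(\hat x),w)\,d\sigma$.
\end{proof}

\subsection{Convergence}

\begin{prop}\label{prop:analytic}
For every $r$, the set $W_r=\{z\in\bT^{\an}\mid h(z)\geq r\}$ is a closed analytic subset of $\bT^{\an}$.
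\end{prop}
\begin{proof}
In the setting above, consider the matrix of series
\begin{equation}
D(z)=\sum_{u\text{ rigid}}T^{\cE(u)-\omega([u],v_0)}\,z^{[u]}\,d_u .
\end{equation}
For each $w\in B$, Gromov compactness for the tame path $(\psi_w)_*J_t$ shows that only finitely many rigid strips have $\cE(\psi_w\circ u)$ below a given bound. By Lemma \ref{lem:energy}, $\cE(u)+\omega([u],w)\to+\infty$. Applying this at the vertices of $B$, we see that the entries of $D$ are analytic functions on the affinoid over $v_0+B$.

Let $z$ be a point of this affinoid, with components $(v_0+w,\chi)$. By Lemma \ref{lem:energy}, the weight of $\psi_w\circ u$ in \eqref{eq:floer} is
\[
T^{b_y(w)-b_x(w)}\;T^{\cE(u)-\omega([u],v_0)}\,z([u]).
\]
So the Floer differential at $z$ is conjugate to $D(z)$ by a diagonal matrix. Therefore
\[
h(z)=\dim CF-2\operatorname{rank}D(z),
\]
and $W_r$ is cut out in this affinoid by minors of $D$. Every box is covered by finitely many of the boxes $v_0+B$, so these affinoids form an admissible cover of $\bT^{\an}$.
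\end{proof}

\section{From Floer cohomology to subtori}

\subsection{Periodic analytic sets}

The following statement involves no symplectic topology.

\begin{prop}\label{prop:periodic}
Let $W\subset\bT^{\an}$ be a closed analytic subset which is invariant under the periods. Let $\Sigma\subset\bT$ be a closed subvariety, defined over $\bC$, such that $W$ and $\Sigma^{\an}$ have the same unitary points. Then every irreducible component $Z$ of $\Sigma$ is a translate of $\bT_U$ for some admissible subspace $U$.
\end{prop}
\begin{proof}
We first show that $Z^{\an}$ is an irreducible component of $W$. The space $Z^{\an}$ is irreducible. Its unitary points form an admissible open subset, which is non-empty because it contains $Z(\bC)$, and which lies in $W$. Hence $Z^{\an}\subset W$.

Let $W'$ be a component of $W$ containing $Z^{\an}$. Choose a complex point of $Z$ lying on no other component of $\Sigma$. Near this point, $W$ coincides with $Z^{\an}$. Hence $W'$ has the same dimension as $Z^{\an}$, and $W'=Z^{\an}$.

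It follows that every translate $q_\lambda Z^{\an}$ is a component of $W$. Let
\[
\Gamma_Z=\{\lambda\in\Gamma\mid q_\lambda Z^{\an}=Z^{\an}\},
\]
and choose a box $B$ with $B+\Gamma=V$. Given $z\in Z^{\an}$, pick $\lambda\in\Gamma$ with $v(z)-\lambda\in B$. The component $q_{-\lambda}Z^{\an}$ then meets the affinoid over $B$. Only finitely many components do so, and therefore $\lambda$ lies in one of finitely many cosets of $\Gamma_Z$. We conclude that
\begin{equation}\label{eq:bounded}
v(Z^{\an})\subset\Gamma_Z+C\qquad\text{for some compact }C\subset V .
\end{equation}

Let $S\subset\bT$ be the stabiliser of $Z$. It is an algebraic subgroup, so its identity component is $\bT_U$ for some rational subspace $U$. If $\lambda\in\Gamma_Z$, then $q_\lambda\in S(\Lambda)$. A power of $q_\lambda$ is thus trivial on $\Gamma\cap U$, and so $\Gamma_Z\subset U^\omega$.

Now let $\gamma\in\Gamma\cap U$. By \eqref{eq:bounded}, the function $\val z(\gamma)=\omega(\gamma,v(z))$ is bounded on $Z(\Lambda)$. A non-constant regular function on an irreducible variety over $\Lambda$ omits only finitely many values, so $z(\gamma)$ is constant on $Z$. Thus $Z$ lies in a single coset of $\bT_U$. As it is invariant under $\bT_U$, it equals that coset.

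Finally, since this coset has a complex point, $v(Z^{\an})=U^\omega$. By \eqref{eq:bounded}, the subgroup $\Gamma_Z$ spans $U^\omega$. Hence $U$ is admissible.
\end{proof}

\subsection{Linearity of the jump loci}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
By Proposition \ref{prop:analytic} and Equations \eqref{eq:periodic} and \eqref{eq:classical}, the pair $(W_s,\Sigma_s)$ satisfies the hypotheses of Proposition \ref{prop:periodic} for every $s$. Now apply Lemma \ref{lem:total}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonvanishing}]
Take $E$ trivial, and let $Z$ be a component of $\Sigma_1$ through the trivial character. As above, $Z=\bT_U$ with $U$ admissible.

Localise the cellular complex of $L$ at the generic point of $Z$. The result is a free complex of length at most $n$ over a local ring of dimension $\dim U$, and its cohomology is non-zero and of finite length. The new intersection theorem \cite[Section 9.4]{BH} states that the dimension of the ring is then at most the length of the complex. So $\dim U\leq n$.

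In Example (3) this forces $U=0$. If $\theta\in\Hom(\Gamma,\bZ)$ restricted to the class of a fibration, the Wang sequence would give $H^*(L;t^\theta)=0$ for generic $t\in\bC^*$, which is a contradiction.
\end{proof}

\section{From subtori to \texorpdfstring{$3$}{3}-manifolds}\label{sec:three}

\subsection{Jump divisors}

Let $N$ be a closed oriented $3$-manifold, and let $\varphi\colon\pi_1N\to\Gamma$ be a homomorphism whose image has rank at least $2$. Let $E$ be a local system on $N$. The group $H^0(N;E\otimes z)$ is non-zero only if the restriction of $z$ to the image of $\varphi$ is one of finitely many characters. So it vanishes outside a subset of codimension at least $2$. By duality, the same holds for $H^3$.

Suppose that $H^*(N;E\otimes z)=0$ for generic $z$. A \emph{jump divisor} of $(N,E)$ is an irreducible hypersurface in $\bT$ along which this cohomology is non-zero.

The Reidemeister torsion of $N$ with coefficients in $E\otimes\bC[\Gamma]$ is a rational function on $\bT$, defined up to units of $\bC[\Gamma]$. At the generic point of any hypersurface, the complex is homotopy equivalent to a square matrix in degrees $1$ and $2$. With the appropriate choice between the torsion and its inverse, the torsion is therefore a Laurent polynomial, and its zero set is the union of the jump divisors.

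\begin{lem}\label{lem:summand}
Let $N$ be a prime summand of a tautologically unobstructed Lagrangian $L$ in a six-torus, and assume that $\varphi(\pi_1N)$ has rank at least $2$. Then every jump divisor of $(N,E)$ is a translate of $\bT_{\bR\gamma}$ for some elliptic vector $\gamma$.
\end{lem}
\begin{proof}
Write $L=N\mathbin{\#}N'$, and extend $E$ to $L$ with trivial holonomy on $\pi_1N'$. A $1$-cocycle on a free product is a pair of $1$-cocycles on the factors. Hence, wherever $H^0(N;E\otimes z)=0$, we have
\[
\dim H^1(L;E\otimes z)=\dim H^1(N;E\otimes z)+\dim Z^1(\pi_1N';E\otimes z).
\]
The last term is upper semicontinuous. The first term on the right vanishes generically. It is positive along a jump divisor, since $\chi(N)=0$ and $H^0$ and $H^3$ vanish at the generic point of the divisor.

So $\dim H^1(L;E\otimes z)$ exceeds its generic value along the divisor, which is therefore a component of some $\Sigma^1_r(L,E)$. Apply Theorem \ref{thm:linear}.
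\end{proof}

\subsection{Torsion of fibred manifolds}\label{sec:fibred}

Let $M$ be a closed oriented $3$-manifold with $b_1(M)\geq2$, and put $A=H_1(M;\bZ)/\text{torsion}$. Suppose that $M$ fibres over the circle, with connected fibre $F$ of positive genus, monodromy $f$, and class $\psi\in H^1(M;\bZ)$.

For a representation $\rho$ of $\pi_1M$, let $\Delta_\rho\in\bC[A]$ be the torsion with coefficients in $\rho\otimes\bC[A]$. Up to a unit, it is the alternating product of the determinants $\det(1-f_*)$ on the twisted homology of $F$, taken over the fraction field of $\bC[\ker\psi]$. In particular it is non-zero.

The twisted Lefschetz formula \cite{Fr83,Ji} states that, up to a unit, and in the completion of $\bC[A]$ with respect to $\psi$,
\begin{equation}\label{eq:zeta}
\Delta_\rho=\exp\sum_{k\geq1}\frac1k\sum_{x}\ind(f^k,x)\,\tr\rho(\gamma_x)\,[\gamma_x].
\end{equation}
Here $x$ runs over the finitely many fixed point classes of $f^k$. The conjugacy class $\gamma_x$ in $\pi_1M$ is that of the corresponding closed orbit of the suspension flow, and $[\gamma_x]\in A$ is its homology class. Note that $\psi(\gamma_x)=k$.

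For $\theta\in H^1(M;\bR)$ and non-zero $Q\in\bC[A]$, let $\wid_\theta Q$ be the difference between the largest and smallest values of $\theta$ on the exponents of $Q$. Write $\|\cdot\|$ for the Thurston norm \cite{Th}. Since $f_*$ is invertible, the determinant formula gives
\[
\wid_\psi\Delta_\rho=-\chi(F)\dim\rho=\|\psi\|\dim\rho .
\]
The same applies to every fibration of $M$. By homogeneity and continuity,
\begin{equation}\label{eq:width}
\wid_\theta\Delta_\rho=\|\theta\|\dim\rho
\end{equation}
whenever $\theta$ lies in the closure of the cone over a fibred face.

\subsection{Hyperbolic pieces}

The first part of Theorem \ref{thm:three} rests on a purely topological statement.

\begin{prop}\label{prop:hyperbolic}
Let $N$ be a closed oriented irreducible $3$-manifold with a hyperbolic piece $P$, where $P=N$ is allowed. Let $\varphi\colon\pi_1N\to\Gamma$ be a homomorphism such that $\varphi(\pi_1P)$ has rank at least $2$. Then some local system on $N$ has a jump divisor which is not a translated subtorus.
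\end{prop}

We argue by contradiction. For the rest of this subsection, assume that all jump divisors of all local systems on $N$ are translated subtori.

By \cite{Ag13,PW}, the group $\pi_1N$ is virtually special. Agol's fibring criterion \cite{Ag08} then gives a finite cover $p\colon M\to N$ on which every class in $H^1(N;\bR)$ pulls back to the closure of the cone over a fibred face; see also \cite{FV}. Fix this cover, and fix one fibration of $M$, with the notation of Section \ref{sec:fibred}. We continue to write $\varphi$ for the induced map $A\to\Gamma$.

\begin{lem}\label{lem:factors}
There are finitely many lines $\ell_1,\dots,\ell_m\subset\Gamma\otimes\bR$, independent of $\rho$, with the following property. For every irreducible factor $Q$ of $\Delta_\rho$, there is a $j$ such that all differences of exponents of $Q$ lie in $\varphi^{-1}(\ell_j)$.
\end{lem}
\begin{proof}
Put $\bT_A=\Hom(A,\bC^*)$, and let $\varphi^*\colon\bT\to\bT_A$ be the induced map. Let $D\subset\bT_A$ be the zero set of $Q$. We claim that $D$ is invariant under $\varphi^*\bT_{\bR\gamma}$ for some non-zero $\gamma\in\Gamma$.

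The claim is clear if $D$ is invariant under $\varphi^*\bT$. Otherwise, $D$ dominates $\bT_A/\varphi^*\bT$. Then every point of a dense open subset of $D$ has the form $\chi\cdot\varphi^*z_0$, where $H^*(M;\rho\otimes\chi)=0$. For the local system $E=p_*(\rho\otimes\chi)$ on $N$, we have
\[
H^*(N;E\otimes z)=H^*(M;\rho\otimes\chi\cdot\varphi^*z).
\]
So each component of the hypersurface $\{z\mid Q(\chi\cdot\varphi^*z)=0\}$ is a jump divisor of $(N,E)$, and by assumption it is a translate of some $\bT_{\bR\gamma}$.

Thus a dense open subset of $D$ is covered by the countably many closed sets
\[
\{\chi'\in D\mid\chi'\cdot\varphi^*\bT_{\bR\gamma}\subset D\}.
\]
Since $D$ is irreducible and $\bC$ is uncountable, one of these sets is all of $D$. This proves the claim.

It follows that $Q$ is an eigenvector for $\varphi^*\bT_{\bR\gamma}$. Hence the differences of its exponents lie in $\varphi^{-1}(\bR\gamma)$. Write $\gamma=\gamma_Q$. For $\theta\in\Hom(\Gamma,\bR)$, we then have $\wid_{\varphi^*\theta}Q=c_Q|\theta(\gamma_Q)|$ for some constant $c_Q\geq0$.

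Our choice of $M$ ensures that \eqref{eq:width} applies to $\varphi^*\theta$. Summing over the factors, with multiplicity, gives
\[
\|\varphi^*\theta\|\dim\rho=\sum_Qc_Q\,|\theta(\gamma_Q)|\qquad\text{for all }\theta\in\Hom(\Gamma,\bR).
\]
If $c_Q>0$, the seminorm $\theta\mapsto\|\varphi^*\theta\|$ is therefore non-differentiable along the hyperplane $\theta(\gamma_Q)=0$. This seminorm is piecewise linear and independent of $\rho$, so there are only finitely many such hyperplanes. They determine the lines $\ell_j$. If $c_Q=0$, any line has the required property, and we may assume that the list is non-empty.
\end{proof}

Put $f$ in Nielsen--Thurston normal form. A component $P'$ of $p^{-1}(P)$ is the mapping torus of a pseudo-Anosov part of $f$. Call a periodic point \emph{regular} if it lies in the interior of this part and is not a singularity of the invariant foliations.

\begin{lem}\label{lem:orbit}
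There is a regular periodic point $x$ such that $\varphi(\gamma_x)\notin\ell_1\cup\dots\cup\ell_m$.
\end{lem}
\begin{proof}
Choose a Markov partition for the pseudo-Anosov part. Its transition graph is strongly connected. Each directed loop codes a closed orbit, and the homology class of that orbit is additive under concatenation of loops.

These classes span $H_1(P';\bQ)$. Indeed, by Fried's theorems \cite{Fr82}, an integral class which is positive on all directed loops is dual to a cross-section of the flow. Suppose that a non-zero integral class $\theta$ vanished on all of them. Then $\psi+k\theta$ would be dual to a cross-section for every $k\in\bZ$. The Thurston norm is linear on the cone of such classes, so $\theta$ would have norm zero. This is impossible, since $P'$ is hyperbolic.

Choose loops whose classes $c_1,\dots,c_s$ span, and a loop of class $c_0$ which visits every vertex. Then every class $c_0+\sum k_ic_i$ with integers $k_i\geq0$ is represented by a directed loop. These classes are Zariski dense in $H_1(P';\bQ)$.

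Since $\varphi(\pi_1P')$ has rank at least $2$, the subspaces $\varphi^{-1}(\ell_j)$ are proper. So are the finitely many lines spanned by the singular and boundary orbits. A loop whose class avoids all these subspaces codes the required point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hyperbolic}]
Let $\rho$ be any representation of $\pi_1M$. By \eqref{eq:zeta}, the part of $\Delta_\rho$ of lowest $\psi$-degree is a monomial. The same is then true of each irreducible factor.

After dividing by these monomials, Lemma \ref{lem:factors} shows that each factor has the form $1+R$, where the exponents of $R$ have positive $\psi$-degree and lie in a single subgroup $\varphi^{-1}(\ell_j)$. The exponents of $\log(1+R)$ lie in the same subgroup. Consequently, the series inside the exponential in \eqref{eq:zeta} is supported on $\bigcup_j\varphi^{-1}(\ell_j)$.

Let $x$ be the point given by Lemma \ref{lem:orbit}, and let $k$ be its least period. The coefficient of $[\gamma_x]$ in this series must vanish, so
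\begin{equation}\label{eq:trace}
\sum_{y\,:\,[\gamma_y]=[\gamma_x]}\ind(f^k,y)\,\tr\rho(\gamma_y)=0\qquad\text{for every }\rho ,
\end{equation}
where $y$ runs over the fixed point classes of $f^k$.

A regular periodic point forms a fixed point class by itself, and its index is $\pm1$ \cite{JG,Bo}. Two fixed point classes have conjugate closed orbits exactly when they differ by a power of $f$ \cite{Ji}. Thus $\gamma_y$ is conjugate to $\gamma_x$ precisely for the $k$ iterates of $x$, and these all have the same index.

The group $\pi_1M$ is conjugacy separable \cite{HWZ}. So it has a finite quotient $G$ in which $\gamma_x$ is not conjugate to any of the finitely many remaining $\gamma_y$. The indicator function of the conjugacy class of $\gamma_x$ in $G$ is a linear combination of characters of $G$. Taking the corresponding linear combination of the identities \eqref{eq:trace} gives $k\cdot\ind(f^k,x)=0$. This is a contradiction.
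\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}(1)]
If the fundamental group of a hyperbolic piece had image of rank at least $2$, Proposition \ref{prop:hyperbolic} would contradict Lemma \ref{lem:summand}. If $L$ itself were hyperbolic, its fundamental group would therefore have cyclic image, contrary to Lemma \ref{lem:rank}.
\end{proof}

\subsection{Tori without elliptic vectors}

\begin{proof}[Proof of Theorem \ref{thm:three}(2)]
Let $N$ be a prime summand with non-zero class in $H_3(X;\bZ)$. There are classes $\theta_1,\theta_2,\theta_3\in H^1(N;\bZ)$, pulled back from $X$, whose cup product is non-zero. In particular, $\varphi(\pi_1N)$ has rank at least $3$, and $N$ is irreducible.

We first show that every class $\theta$ pulled back from $H^1(X;\bZ)$ has Thurston norm zero. By a theorem of Friedl and Nagel \cite{FN}, there is a local system $E$ on $N$ whose one-variable torsion with respect to $\theta$ is non-zero and has degree $\|\theta\|\operatorname{rank}E$. Then $H^*(N;E\otimes t^\theta)=0$ for generic $t$. So the torsion over $\bC[\Gamma]$ is defined, and it specialises to this one-variable torsion.

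If $\|\theta\|>0$, the torsion over $\bC[\Gamma]$ is therefore not a unit, and $(N,E)$ has a jump divisor. Lemma \ref{lem:summand} then produces an elliptic vector, contrary to the hypothesis.

It follows that $\theta_1$ is dual to a union of incompressible tori. On one of them, say $S$, the class $\theta_2\cup\theta_3$ is non-zero.

Suppose that $N$ is not modelled on Euclidean, Nil or Sol geometry. Then $S$ is homotopic into a piece $P$ of the geometric decomposition, and $P$ is either hyperbolic or Seifert fibred over a hyperbolic orbifold \cite{AFW}. The Thurston norm is additive over the pieces \cite{EN}, so $\theta_2$ and $\theta_3$ have norm zero on $P$. There are two cases.
\begin{itemize}
\item If $P$ is hyperbolic, both classes vanish on $P$.
\item If $P$ is Seifert fibred, both classes vanish on its fibre. Moreover, $\pi_1S$ contains a non-trivial power of the fibre, because the orbifold group contains no $\bZ^2$.
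\end{itemize}
In either case $\theta_2\cup\theta_3$ vanishes on $S$, which is a contradiction.

So $N$ is a Euclidean, Nil or Sol manifold with $b_1(N)\geq3$, and hence is a $3$-torus. The map $\varphi$ embeds $\pi_1N$ in $\Gamma$. Since $\omega$ vanishes on $L$, its cohomology class pulls back to zero on $N$. The image of $\pi_1N$ therefore spans a rational Lagrangian subspace, and the class of $N$ is a multiple of that of the corresponding linear torus.
\end{proof}

\end{document}
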